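\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bL}{\mathbb L}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\QH}{\mathit{QH}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\crit}{\mathrm{crit}}

\begin{document}
\title{Symplectic cohomology relative to a normal crossings divisor}
\author{Claude}
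\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the deformed symplectic cohomology of a monotone symplectic manifold relative to a simple crossings divisor with arbitrary positive weights, in terms of the cohomology of the strata. The result holds for every such divisor with rational coefficients, and integrally if the divisor is nef or its strata have torsion-free cohomology. For a smooth divisor we also determine the action of the deformation parameter. As an application, we compute the relative symplectic cohomology of the skeleton over any field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $(M^{2n},\omega)$ be a closed symplectic manifold with $[\omega]=2c_1(M)$. Let $D=D_1\cup\dots\cup D_N$ be an orthogonal simple crossings symplectic divisor, with
\begin{equation}
2c_1(M)=\sum_i\lambda_i[D_i]\in H^2(M;\bQ),\qquad \lambda_i\in\bQ^{>0}.
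\end{equation}
Write $X=M\setminus D$ and $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=M$. The coefficient ring $\Bbbk$ is $\bZ$ or a field. Floer cylinders which cross $D$ deform the symplectic cohomology of $X$ over
\[
R=\Bbbk[q_1,\dots,q_N],\qquad \deg(q_i)=\lambda_i.
\]
For a smooth anticanonical divisor ($N=1$, $\lambda_1=2$), Pomerleano and Seidel \cite[Theorem 1.2.1]{PS} computed the deformed theory additively:
\begin{equation}\label{eq:ps}
\SH^*_q(M,D)\cong H^*(M)[q]\oplus\bigoplus_{w\geq1}H^*(D)z^w.
\end{equation}

This leaves three questions. The first concerns crossings. Borman, El Alami and Sheridan \cite{BES}, building on work of Borman, Sheridan and Varolgunes \cite{BSV}, showed that if all $\lambda_i\leq2$, the deformation becomes quantum cohomology after the $q_i$ are inverted. They asked for the analogue of \eqref{eq:ps} \cite[Section 1.3]{BES}. The second is the action of $q$ on the summands $H^*(D)z^w$, which was expected to involve punctured Gromov-Witten invariants \cite[Remark 1.2.9]{PS}; see \cite{PS26} for further partial information. The third concerns weights $\lambda_i>2$, where only a summand of quantum cohomology is conjectured to be visible from $X$ \cite[Section 1.6.2]{BSV}.

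\subsection{Results}
In Section \ref{sec:def} we define a graded $R$-module $\SH^*_q(M,D)$ for every pair as above. Setting all $q_i=0$ on the chain level gives $\SH^*(X)$, and inverting them gives quantum cohomology. In the smooth anticanonical case it is the module from \cite{PS}. It carries commuting $R$-linear endomorphisms $a_1,\dots,a_N$, where $a_i$ is the cap product with $D_i$ divided by $q_i$.

For $w\in\bN^N=\bZ_{\geq0}^N$, let $I(w)=\{i:w_i>0\}$. Let $\one_I\in\bN^N$ be the indicator vector of $I$. Call $D$ \emph{nef} if there is a compatible almost complex structure preserving each $TD_i$, all of whose holomorphic spheres have nonnegative intersection number with each $D_i$. This is automatic when each $[D_i]$ is a positive multiple of $c_1(M)$, in particular for $N=1$.

\begin{theorem}\label{th:main}
Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $\Bbbk$ is a field whose characteristic is zero or greater than $n$;
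\item[(ii)] all $H^*(D_I;\bZ)$ are torsion-free;
\item[(iii)] $D$ is nef.
\end{itemize}
Then there are maps $t_I:H^*(D_I)\to\SH^*_q(M,D)$ such that
\begin{equation}\label{eq:main}
\begin{aligned}
\bigoplus_{w\in\bN^N}H^*(D_{I(w)})[\,q_j:j\notin I(w)\,]\,z^w&\longrightarrow\SH^*_q(M,D),\\
b\,q^mz^w&\longmapsto q^ma^{w-\one_{I(w)}}\,t_{I(w)}(b)
\end{aligned}
\end{equation}
is an isomorphism of graded $\Bbbk$-modules, where $\deg(z_i)=2-\lambda_i$.
\end{theorem}

Thus, over $\bQ$ there is no condition on the divisor or its weights. Case (iii) contains \eqref{eq:ps}. The following weaker statement needs none of (i)--(iii).

\begin{theorem}\label{th:finite}
$\SH^*_q(M,D)$ is finitely generated over $R[a_1,\dots,a_N]$.
\end{theorem}

Now take $N=1$, with any weight. Let $\iota:D\to M$ be the inclusion, and write $s=t_\emptyset$, $t=t_{\{1\}}$, extended $q$-linearly. Using the small quantum product, in which a sphere $B$ has weight $q^{B\cdot D}$, set
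\[
g(x)=q^{-1}\big([D]\ast_qx-[D]\smile x\big)\in H^*(M)[q].
\]

\begin{theorem}\label{th:smooth}
For smooth $D$, the $\Bbbk[q,a]$-module $\SH^*_q(M,D)$ is generated by $H^*(M)\oplus H^*(D)$, via $(s,t)$, subject only to the relations
\begin{equation}\label{eq:relations}
q\,t(b)=s(\iota_*b),\qquad a\,s(x)=t(\iota^*x)+s(g(x)).
\end{equation}
\end{theorem}

For anticanonical $D$, relations of this form appear in \cite[Lemmas 8.2.1 and 8.3.1]{PS}. The new point is that they are complete. Hence the $q$-action is determined by $\iota^*$, $\iota_*$ and $[D]\ast_q$.

\begin{corollary}\label{th:undeformed}
For smooth $D$, there is a short exact sequence $0\to\operatorname{coker}(m_0)\to\SH^*(X)\to\ker(m_0)\to0$, where $m_0$ is the endomorphism
\[
m_0=\begin{pmatrix}a-g|_{q=0}&-\iota_*\\-\iota^*&0\end{pmatrix}
\quad\text{of }\big(H^*(M)\oplus H^*(D)\big)[a].
\]
\end{corollary}

In contrast with the chain level formula of Diogo and Lisi \cite{DL}, this uses no Gromov-Witten invariants of $D$, and no relative ones.

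Return to general $D$. Let $\Gamma=\gamma\bZ\subset\bQ$, $\gamma>0$, be the group generated by $1$ and the $\lambda_i$. Set $\Lambda=\Bbbk[T^{\pm1}]$ with $\deg(T)=\gamma$, and $q_i=T^{\lambda_i/\gamma}$. Let $\QH_\crit$ be the summand of $\QH=\QH^*(M;\Lambda)$ on which quantum multiplication by $[D_i]$ is nilpotent for every $i$ with $\lambda_i>2$. Let $\bL\subset X$ be the skeleton, and $\SH^*_M(\bL;\Lambda)$ its relative symplectic cohomology in the sense of \cite{BSV}.

\begin{theorem}\label{th:skeleton}
Over any field, the restriction map $\QH\to\SH^*_M(\bL;\Lambda)$ induces an isomorphism
\[
\QH_\crit\cong\SH^*_M(\bL;\Lambda).
\]
Moreover, there is a spectral sequence $\SH^*(X)\otimes\Lambda\Rightarrow\QH_\crit$, which degenerates at a finite page.
\end{theorem}

This isomorphism is what the conjectures in \cite[Section 1.6.2]{BSV} and \cite[Conjecture 1.1]{BES} jointly predict. The case where all $\lambda_i\leq2$ is covered by \cite{BSV}. For a smooth divisor of degree $k\geq2$, Jo and Kang \cite{JK} showed that the restriction map is an isomorphism with $\bZ/k$-coefficients.

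\begin{remark}
We do not complete with respect to the $q_i$. This is immaterial if all $\lambda_i\leq2$, because degrees are then bounded below. Otherwise it matters. For a hyperplane in $\bC P^n$, the variable $q$ acts invertibly and the completion is zero; compare \cite[Remark 4.1.7]{PS}.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. The use of a mixed index to discard orbits in $D$ is from \cite{BSV,BES}. The strategy of combining thimbles with an action filtration, and the operators $a_i$, follow \cite{PS}. The reduction to the vectors $\one_I$ is modelled on \cite{GP}. The connection is from \cite{Se18,PS23,PS}, and finite generation results for smooth anticanonical divisors are in \cite{PS23}. The main additions here are a direct computation of the low energy theory, in which the orbits in $D$ are retained, and the use of the connection to prove degeneration.
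\end{remark}

\begin{remark}
We do not know whether Theorem \ref{th:main} holds when (i)--(iii) all fail. The $t_I$ are geometrically defined in case (iii), but otherwise depend on a choice of lift. For $N>1$ we have not determined the full $R$-action. Also for $N>1$, our differential counts the same kind of curves as that in \cite{BES}, but we have not proved a comparison with the Maurer-Cartan model used there.
\end{remark}

Section \ref{sec:def} contains the definitions, and Section \ref{sec:low} the low energy computation. Section \ref{sec:action} proves Theorem \ref{th:finite} and case (iii) of Theorem \ref{th:main}. Section \ref{sec:connection} proves the other two cases. Section \ref{sec:smooth} treats smooth divisors, including the comparison with \cite{PS}, and Section \ref{sec:skeleton} treats the skeleton.

\section{Deformed symplectic cohomology}\label{sec:def}

If a Hamiltonian rotates fast enough around $D$, its orbits in $D$ do not affect a given range of degrees and actions. We use this to define the theory as a direct limit.

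\subsection{Geometric setup}
We use the following consequences of orthogonality \cite[Section 5]{Mc}, \cite[Sections 2 and 4]{BSV}. Near each $D_i$ there is a function $r_i\geq0$ generating a circle action. Around each point of $D_I$ there are Darboux coordinates with $r_i=\pi|\xi_i|^2$ for $i\in I$. The form $\omega|X$ has a primitive $\theta$ whose Liouville field satisfies $Z.r_i=r_i-\lambda_i$ near $D_i$. The skeleton $\bL$ consists of the points whose $Z$-trajectory exists for all times.

Take a smoothed maximum of the functions $1-r_i/\lambda_i$, homogeneous of degree one and nondecreasing in each of them, and extend it using the Liouville flow. This gives a continuous $\rho:M\to[0,\infty)$ which vanishes exactly on $\bL$, is smooth elsewhere, and satisfies $Z.\rho=\rho$. Put $\lambda_{\max}=\max_i\lambda_i$. We smooth so little that, along $D$, the function $\rho$ involves only those $r_i$ which are small, and $1\leq\rho\leq1+1/(2\lambda_{\max})$.

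A Hamiltonian is \emph{tangent to $D_i$} if its vector field is. A compatible almost complex structure is tangent to $D_i$ if it preserves $TD_i$. Data tangent to all $D_i$ are called \emph{admissible}. Admissible almost complex structures form a nonempty contractible space. An admissible Hamiltonian has arbitrarily small nondegenerate admissible perturbations: go through the strata by increasing dimension, perturb on the stratum, and add small multiples of the $r_i$ nearby. For data tangent to $D_i$, a solution of
\begin{equation}\label{eq:floer}
\partial_su+J_{s,t}(\partial_tu-X_{s,t})=0
\end{equation}
which is not contained in $D_i$ meets it in isolated points of positive multiplicity, by the Gromov trick \cite[Lemma 2.1.1]{PS}.

Our conventions are those of \cite{PS}: $\omega(\cdot,X_H)=dH$, the input $x_+$ is at $s=+\infty$, and the output $x_-$ is at $s=-\infty$. All orbits are one-periodic and contractible in $M$. An orbit with a cap $y$ has action $A(x,y)=\int H_t(x)\,dt-\int y^*\omega$. It has a mean index $\Delta(x,y)$, which varies continuously. If it is nondegenerate, it has a Conley-Zehnder index, normalized to be the Morse index for $C^2$-small functions, and $\Delta\leq\ind\leq\Delta+2n$ \cite{SZ}. For orbits in $X$, put
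\[
A(x)=A(x,y)+\sum_i\lambda_i\,(y\cdot D_i),\qquad
\deg(x)=\ind(x,y)+\sum_i\lambda_i\,(y\cdot D_i).
\]
These are independent of $y$, and $A(x)=\int H_t(x)\,dt-\int x^*\theta$. For any orbit, the number
\[
\mu(x)=\Delta(x,y)-A(x,y)
\]
is also independent of $y$. It is a version of the mixed index of \cite{BSV}. Write $E(u)=\int|\partial_su|^2$ and $E^{\mathrm{top}}(u)=E(u)-\int\partial_sH$. The index and energy formulae give
\begin{equation}\label{eq:mixed}
\big|\ind(u)-E^{\mathrm{top}}(u)-\mu(x_-)+\mu(x_+)\big|\leq2n.
\end{equation}
On the thimble $(\bR\times S^1)\cup\{+\infty\}$, the same holds with $\mu(x_+)=0$.

\begin{definition}
An admissible Hamiltonian is $K$-steep if $\mu(x)>K$ for all its orbits in $D$.
\end{definition}

This is an open condition. Suppose that near $D$, the Hamiltonian is locally a function of the small $r_i$, with $\nu_i=-\partial H/\partial r_i\geq0$. In our coordinates, the linearized flow along an orbit is the clockwise rotation with speeds $\nu_i$, composed with a shear. The cap inside the chart has area $-\sum\nu_ir_i$ and mean index $2\sum\nu_i$. Hence
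\begin{equation}\label{eq:steep}
\mu(x)=\sum_i(2-r_i)\nu_i-H(x)\geq\sum_i\nu_i-H(x).
\end{equation}

Call a smooth $h:[0,\infty)\to\bR$ a \emph{profile} if it is convex, constant near $0$, and affine on a neighbourhood of $[1,\infty)$.

\begin{lemma}\label{th:cofinal}
For any $K$ and any $c\in\bR\cup\{\infty\}$, the $K$-steep functions $h(\rho)$, where $h$ is a profile with $h(0)<c$, are cofinal among Hamiltonians with $H|\bL<c$.
\end{lemma}

\begin{proof}
Without steepness this is clear. If $h$ has final slope $\sigma$, then along $D$ we have $\sum\nu_i(\lambda_i-r_i)=\sigma\rho\geq\sigma$. So \eqref{eq:steep} gives $\mu\geq\sigma/(2\lambda_{\max})-h(1)$. One can increase $\sigma$ arbitrarily while hardly changing $h(1)$.
\end{proof}

\subsection{Compactness}
Consider Floer's equation, or a family of equations \eqref{eq:floer} with a compact $p$-dimensional parameter space, over whose boundary the cylinder may break. Assume that $\int\max_{S^1\times M}(\partial_sH)^+\,ds\leq1$ throughout. We allow conditions $u(z_j)\in Y_j$ at $e$ distinct points, where the $Y_j$ are closed codimension two submanifolds avoiding the orbits in $X$.

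\begin{lemma}\label{th:compact}
Given $k$ and $e$, there is a $K$ with the following property. Suppose that the data are admissible and generic, and that the Hamiltonians on all ends and necks are nondegenerate and $K$-steep. Then each moduli space of expected dimension zero with $\mu(x_+)\leq k$ consists of regular solutions with limits in $X$, and equals its Gromov compactification.
\end{lemma}

\begin{proof}
By perturbing away from $D$, we make all solutions not contained in $D$ regular in their parametrized moduli spaces, with transverse evaluation maps \cite{FHS}. We assume nothing about solutions inside $D$.

Let $u$ be a point of the compactification, so $\ind(u)+p\leq2e+1$. By \eqref{eq:mixed}, $\mu(x_-)$ is bounded above in terms of $k$ and $e$. Hence $x_\pm\subset X$ for large $K$. Suppose that an intermediate orbit lies in $D$, and let $x$ be the leftmost one. The cylinders to its left are not contained in $D$, so their indices add up to at least $-p$. Their topological energies add up to at most $E^{\mathrm{top}}(u)+1$. Applying \eqref{eq:mixed} to their concatenation, and then to $u$, gives
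\[
\mu(x)\leq\mu(x_-)+p+E^{\mathrm{top}}(u)+1+2n\leq\mu(x_+)+\ind(u)+p+1+4n.
\]
For large $K$, this is a contradiction.

All cylindrical components are therefore regular, and we count dimensions as usual for monotone manifolds \cite{HS}. Discarding a bubble tree lowers the index by twice its Chern number. If the tree is attached at $z_j$ and has Chern number at least $2$, we also discard the condition at $z_j$. If it is attached at $z_j$ and has Chern number $1$, we instead require $u(z_j)$ to lie on $D$, or on a Chern number $1$ sphere not contained in $D$. Such spheres are simple and generically regular, so this is still a codimension two condition, which generically no point on an orbit in $X$ satisfies. In every case, and also if the cylinder breaks, we arrive at a regular space of negative dimension.
\end{proof}

These compact regular spaces persist under any small perturbation of the data, admissible or not. Their counts are therefore matrix entries of the corresponding operations in the ordinary Floer theory of $M$, and inherit the relations between those operations. The additional information is that the output lies in $X$, that $u\cdot D=(u\cdot D_i)_i\in\bN^N$, and that $u\cdot D_i$ is at least the number of conditions with $Y_j=D_i$.

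From now on, every chain level statement refers to degrees below some arbitrary fixed bound. \emph{Steep} means $K$-steep, with $K$ large compared to that bound.

\subsection{The definition}
Let $L$ be a $\Gamma$-graded $R$-module, and $H$ a nondegenerate steep Hamiltonian. Let $\CF_+(H;L)$ be spanned by the $x\otimes l$, where $x$ is an orbit in $X$ and $l\in L$ is homogeneous with $A(x)+\deg(l)>0$. If such an element has degree $k$, then $\mu(x)<k$. By Lemma \ref{th:compact}, the count of Floer cylinders in $M$,
\[
\partial(x_+\otimes l)=\sum_u\pm\,x_-\otimes q^{u\cdot D}l,
\]
defines a differential. For $H<H'$, monotone continuation maps make the cohomology groups $\HF_+(H;L)$ into a directed system. We set
\begin{equation}\label{eq:definition}
\SH^*(M,D;L)=\varinjlim_H\HF^*_+(H;L),\qquad \SH^*_q(M,D)=\SH^*(M,D;R).
\end{equation}
The limit is over all nondegenerate steep Hamiltonians, so it includes adding large constants. By Lemma \ref{th:cofinal}, it does not depend on the degree bound.

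For $H'>H+\lambda_i$, count solutions of a monotone continuation equation from $H$ to $H'-\lambda_i$ with $u(0,0)\in D_i$, using the weight $q_i^{-1}q^{u\cdot D}\in R$. This gives a chain map $\CF_+(H;L)\to\CF_+(H';L)$. In the limit we get an endomorphism $a_i$ of \eqref{eq:definition}, of degree $2-\lambda_i$ and natural in $L$. The usual homotopy, in which two marked points pass each other without colliding, shows that $a_ia_j=a_ja_i$.

\begin{proposition}\label{th:properties}
(i) The functor $L\mapsto\SH^*(M,D;L)$ commutes with shifts and direct limits. It takes short exact sequences to long exact sequences of $R[a_1,\dots,a_N]$-modules.

(ii) If all $q_i$ act invertibly on $L$, then $\SH^*(M,D;L)\cong H^*(M;L)$, and $q_ia_i$ is quantum multiplication by $[D_i]$.

(iii) For $L=\Bbbk$, with all $q_i$ acting by zero, $\SH^*(M,D;L)\cong\SH^*(X)$.
\end{proposition}

\begin{proof}
(i) The functor $\CF_+(H;\cdot)$ is exact and commutes with direct limits. Shifting $L$ amounts to adding a constant to $H$.

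(ii) By steepness, $\CF_+(H;L)$ is the entire positive action part of the ordinary Floer complex of $M$, in our range of degrees. The limit removes the restriction on the action. Now apply \cite{PSS}.

(iii) Only curves disjoint from $D$ contribute. Use perturbations of $h(\rho)$, where the final slope is not a Reeb period. Take $J$ of contact type along a level set $\rho=\rho_0<1$ in the affine region. The integrated maximum principle \cite[Lemma 7.2]{AS} confines the curves to the Liouville domain $\{\rho\leq\rho_0\}$. We are then taking the limit of positive action Floer groups in the Liouville completion, over Hamiltonians whose values and slopes both tend to infinity. That limit is $\SH^*(X)$.
\end{proof}

\section{Low energy thimbles}\label{sec:low}

At low energy there is no bubbling, and we can include the orbits in $D$. This allows us to lower the slopes until only critical points on a single stratum remain.

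\subsection{Winding numbers}
Fix an admissible $J_0$. Take $S\subset\{1,\dots,N\}$ and slopes $\sigma_i\in\bR^{>0}\setminus\bZ$ for $i\in S$. A \emph{small Hamiltonian} is a slight nondegenerate perturbation, tangent to the $D_i$ with $i\in S$, of
\begin{equation}\label{eq:small}
\sum_{i\in S}\psi_i(r_i).
\end{equation}
Here $\psi_i$ is convex, supported near $0$, and has derivative $-\sigma_i$ very close to $0$. By shrinking the supports, we can make it as $C^1$-small as we like. All equations in Sections \ref{sec:low}--\ref{sec:connection} will have $J$ close to $J_0$, and $|X_{s,t}|$ and $\int\max|\partial_sH|\,ds$ small.

Every orbit is short, so it has a small cap $y_x$. The capped orbit $\tilde x=(x,y_x)$ has action close to zero and nonnegative index. A solution $u$ on the cylinder or thimble closes up to a sphere $B(u)$, and $E(u)$ is close to $2c_1(B(u))$. Hence $c_1(B(u))\geq0$. We say that $u$ has \emph{low energy} if equality holds.

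\begin{lemma}\label{th:small}
If $u$ has low energy, then $B(u)\cdot D_i=0$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that $|X_{s,t}|\leq\delta$ and $E(u)\leq\delta$. Let $U$ be the bounded open set of those $s$ with $\|\partial_su(s,\cdot)\|_{L^2}>\delta$. For $s\notin U$, the loop $u(s,\cdot)$ has length at most $2\delta$. Over $U$ we have $\|\partial_tu\|_{L^2}\leq2\|\partial_su\|_{L^2}$, so that part of $u$ has area at most $2\delta$.

On the open set of $s$ where the loop has length less than $3\delta$, close up $u|[s,\infty)\times S^1$ with small caps, and let $k(s)$ be its intersection number with $D_i$. This function is locally constant. The complement of its domain is covered by finitely many components of $U$. The values of $k$ at the two ends of such a component differ by the intersection number of a sphere of area $O(\delta)$. That integer vanishes for small $\delta$. So $k$ takes the same value near $\pm\infty$.
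\end{proof}

For $i\in S$, define
\[
v_i(x)=\begin{cases}-y_x\cdot D_i&x\not\subset D_i,\\ \sigma_i&x\subset D_i.\end{cases}
\]
Since $\sigma_i\notin\bZ$, orbits close to $D_i$ lie in $D_i$. Comparison with \eqref{eq:small} then shows that in the first case, $v_i(x)\in\{0,\dots,\lfloor\sigma_i\rfloor\}$. The next estimate is of the same kind as \cite[Lemma 2.1.1]{PS} and those in \cite[Section 6]{Se21}.

\begin{lemma}\label{th:winding}
Let $u$ be a low energy solution for data tangent to $D_i$, and suppose that $u$ is not contained in $D_i$. Then
\begin{equation}\label{eq:winding}
\lfloor v_i(x_-)\rfloor\geq\lceil v_i(x_+)\rceil+\#u^{-1}(D_i),
\end{equation}
where $v_i(x_+)=0$ for a thimble. If $u$ is contained in $D_i$, the same inequality bounds the number of zeros of any nonzero element in the kernel of the normal part of the linearized operator.
\end{lemma}

\begin{proof}
Let $v(s)$ be minus the intersection number of $D_i$ with the small cap of $u(s,\cdot)$, when defined. By Lemma \ref{th:small}, for $s\ll0\ll s'$ the difference $v(s)-v(s')$ is the intersection number of $u|[s,s']\times S^1$ with $D_i$. At an end whose limit is outside $D_i$, we have $v(s)=v_i(x_\pm)$.

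At an end whose limit is in $D_i$, the normal coordinate of $u$ is a nonzero decaying solution of a linear Cauchy-Riemann equation. Such a solution is eventually nowhere zero, and has the winding number of an eigenfunction of the asymptotic operator, for an eigenvalue of the sign which permits decay \cite{Si}. The extremal winding numbers for each sign depend only on the Conley-Zehnder index \cite[Section 3]{HWZ}. So we may compute them for the rotation with slope $\sigma_i$, where the solutions are
\[
e^{2\pi(\sigma_i-v)s}\,e^{-2\pi\sqrt{-1}\,vt},\qquad v\in\bZ.
\]
Decay at $+\infty$ requires $v\geq\lceil\sigma_i\rceil$, and decay at $-\infty$ requires $v\leq\lfloor\sigma_i\rfloor$. Positivity of intersections now gives \eqref{eq:winding}. The linear case is identical.
\end{proof}

Let $V(H)$ be the complex spanned by all $\tilde x$, including those in $D$, with the low energy differential. To define it, and the maps below, we start with data tangent to the relevant $D_i$ and perturb slightly to achieve regularity. By compactness, a matrix entry can be nonzero only if there is a corresponding broken low energy solution for the unperturbed data.

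For $w\in\bN^N$, suppose that $I(w)\subset S$ and $\sigma_i>w_i-1$ for $i\in I(w)$. Set
\[
V_w(H)=\operatorname{span}\{\tilde x: v_i(x)>w_i-1\text{ for all }i\in I(w)\}.
\]

\begin{lemma}\label{th:invariance}
(i) $V_w(H)$ is a subcomplex. Continuation maps between any two such Hamiltonians restrict to homotopy equivalences between these subcomplexes.

(ii) If $i\in S$ and $\sigma_i>w_i$, the low energy cap product with $D_i$ restricts to a map $\kappa_i:V_w(H)\to V_{w+e_i}(H)$, where $e_i$ is the $i$-th basis vector.
\end{lemma}

\begin{proof}
Follow a broken solution from input to output. A component inside $D_i$ has output with $v_i=\sigma_i>w_i-1$. By \eqref{eq:winding}, any other component does not decrease $v_i$. This applies to differentials, to continuation maps in both directions, and to the homotopies between their compositions and the identity. That proves (i). In (ii), the component with the marked point either lies in $D_i$, or meets $D_i$ and has output with $v_i\geq w_i+1$.
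\end{proof}

\subsection{The thimble isomorphism}\label{subsec:thimble}
Write $I=I(w)$ and $|w|=\sum w_i$. Take a $C^2$-small function $f$ on $D_I$ which is Morse-Smale for the metric given by $J_0$. Let $W^s(c)\subset D_I$ be the stable manifolds of $-\nabla f$. On the thimble, fix pairwise distinct points $z_{ij}\neq+\infty$, for $i\in I$ and $1\leq j\leq w_i-1$. Count low energy solutions with
\[
u(+\infty)\in W^s(c),\qquad u(z_{ij})\in D_i.
\]
Such a thimble either lies in $D_i$, or meets it in at least $w_i$ points. By \eqref{eq:winding}, the count takes values in $V_w(H)$, and so do the homotopies between different choices. We get
\[
\tau_w:H^*(D_I)\longrightarrow H^{*+2|w|}(V_w(H)),
\]
compatible with continuation maps.

\begin{proposition}\label{th:low}
$\tau_w$ is an isomorphism. In the situation of Lemma \ref{th:invariance}(ii),
\begin{equation}\label{eq:kappa}
\kappa_i\tau_w(b)=\tau_{w+e_i}(b|D_{I\cup\{i\}}).
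\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{th:invariance}, it suffices to prove the first statement for one Hamiltonian. Let $H_w$ have $S=I$ and slopes $w_i-1/2$. Choose the perturbation so that $H_w$ is time-independent near $D_I$, and restricts to $f$ plus a constant on $D_I$. Orbits outside $D_i$ have $v_i\leq w_i-1$. Hence $V_w(H_w)$ is spanned by the critical points of $f$, with indices raised by $2|w|$.

As unperturbed data, take $(H_w,J_0)$ on the cylinder and $(\beta(s)H_w,J_0)$ on the thimble, for a cutoff function $\beta$. Consider a broken solution contributing to $\tau_w$. By \eqref{eq:winding}, a component not contained in $D_i$ would have output with $v_i\geq w_i$, and there is no such orbit. So all components lie in $D_I$.

For each of them, \eqref{eq:floer} gives
\[
0=\int u^*\omega=\int|\partial_tu|^2-\int\langle X_s,\partial_tu\rangle.
\]
The integral of a one-form over a loop is bounded by a constant times its $C^1$-norm times the square of the length. So the last term is at most $C\|f\|_{C^2}\int|\partial_tu|^2$ in absolute value. This forces $\partial_tu=0$; compare \cite{SZ}. The broken solution is thus a reparametrized broken gradient line. In expected dimension zero, the Morse-Smale condition says that it is constant.

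The constant thimbles are regular. In the directions tangent to $D_I$, the kernel of the linearized operator is the negative eigenspace of the Hessian, which is complementary to $T_cW^s(c)$. In the direction normal to $D_i$, the operator has index $2w_i$. By Lemma \ref{th:winding}, an element of its kernel which vanishes at $w_i$ points is zero. Hence, after perturbation, $\tau_w$ takes each critical point to itself up to sign.

For \eqref{eq:kappa}, glue the cylinder to the thimble. If $i\in I$, the result is the count defining $\tau_{w+e_i}$. If $i\notin I$, choose $f$ to have a normal minimum along $D_{I\cup\{i\}}$, and move the new marked point to $+\infty$, avoiding the other points. In the limit, the condition there becomes $u(+\infty)\in W^s(c)\cap D_i$, which describes restriction in Morse theory. These homotopies take values in $V_{w+e_i}(H)$, again by \eqref{eq:winding}.
\end{proof}

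\section{The action filtration}\label{sec:action}

The low energy theory is the first page of a spectral sequence. This reduces Theorem \ref{th:main} to lifting finitely many of its summands.

\subsection{The spectral sequence}
Let $H$ be a small Hamiltonian with $S=\{1,\dots,N\}$ and large slopes. For $p\in\Gamma$, set
\[
F^p=\HF_+(H-p+\gamma/2;R).
\]
By \eqref{eq:steep}, this is defined once the slopes are large compared to $|p|$ and the degree bound. All actions of $H$ are close to $\Gamma$, so adding a small constant does not change the complex. Continuation maps in both directions then show that $F^p$ is independent of $H$. By cofinality, $\SH^*_q(M,D)=\varinjlim_{p\to-\infty}F^p$.

Write $k\in\bZ^N$ as $k^+-k^-$, where $k^\pm\in\bN^N$ have disjoint supports. For an orbit in $X$, identify $\tilde x$ with $x\otimes q^{v(x)}$. Then $q^k\tilde x$ has coefficient in $R$ exactly if $\tilde x\in V_{k^-}(H)$. Orbits in $D$ have large index. So in our range of degrees, the complex defining $F^p$ is
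\[
\bigoplus_{\lambda\cdot k\geq p}q^k\,V_{k^-}(H).
\]
In this basis a solution $u$ has weight $q^{B(u)\cdot D}$. It either raises $\lambda\cdot k$ by a positive even integer, or has low energy and preserves $k$, by Lemma \ref{th:small}. We get long exact sequences
\begin{equation}\label{eq:couple}
\cdots\to F^{p+\gamma}\to F^p\to E_1^p\to\cdots,\qquad
E_1^p=\bigoplus_{\lambda\cdot k=p}q^k\,H^*(V_{k^-}(H)).
\end{equation}
Since $F^p$ vanishes in degrees less than $p$, the resulting spectral sequence converges to $\SH^*_q(M,D)$.

The operators $q_i$ and $a_i$ act on \eqref{eq:couple}, shifting $p$ by $\lambda_i$ and $-\lambda_i$ respectively. On $E_1$, we have $a_i=q_i^{-1}\kappa_i$. Proposition \ref{th:low} therefore says:
\begin{equation}\label{eq:generation}
\parbox{0.82\textwidth}{For $I=I(k^-)$, the $k$-th summand of $E_1$ is a copy of $H^*(D_I)$. It is the isomorphic image of the $(-\one_I)$-th summand under $q^{k^+}a^{k^--\one_I}$.}
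\end{equation}

\begin{proof}[Proof of Theorem \ref{th:finite}]
By \eqref{eq:generation}, $E_1$ is finitely generated over the noetherian ring $R[a_1,\dots,a_N]$. So is its subquotient $E_\infty$. The filtration of $\SH^*_q(M,D)$ is exhaustive, and eventually zero in each degree. Hence lifts of homogeneous generators of $E_\infty$ generate $\SH^*_q(M,D)$.
\end{proof}

\begin{lemma}\label{th:lift}
Suppose that each $q^{-\one_I}\tau_{\one_I}$ lifts to a linear map $t_I:H^*(D_I)\to F^{-\lambda\cdot\one_I}$. Then \eqref{eq:main} is an isomorphism. It identifies $F^p$ with the span of the terms $b\,q^mz^w$ for which $\lambda\cdot(m-w)\geq p$.
\end{lemma}

\begin{proof}
By \eqref{eq:generation}, the terms with $\lambda\cdot(m-w)=p$ give a right inverse of $F^p\to E_1^p$. So \eqref{eq:couple} breaks up into split short exact sequences. In each degree, use descending induction on $p$, and then pass to the limit.
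\end{proof}

\subsection{Nef divisors}\label{subsec:nef}
Here the lifts are obtained by dividing the ordinary thimble map by $q^{\one_I}$.

\begin{proof}[Proof of Theorem \ref{th:main}(iii)]
Take $J_0$ as in the definition of nef. By Gromov compactness, the same inequalities hold for spheres of Chern number at most $n$, for all $J$ near $J_0$. Choose generic admissible data on the thimble and cylinder, with such $J$. Then perturb them slightly, giving up admissibility, so that the thimbles of all energies with $u(+\infty)\in W^s(c)\subset D_I$ define a chain map to the ordinary Floer complex of $M$. This map represents the Gysin map followed by the isomorphism of \cite{PSS}.

We claim that for a sufficiently small perturbation, every thimble counted has output in $X$ and satisfies $u\cdot D\geq\one_I$. Otherwise, we get a Gromov limit for the admissible data which violates this. Its index, without the incidence condition, is at most $2n$. The first part of the proof of Lemma \ref{th:compact} shows that all its orbits lie in $X$. The thimble and cylinders therefore have nonnegative index, and the bubbles have total Chern number at most $n$. So every component has nonnegative intersection number with every $D_i$. For $i\in I$, the thimble with its bubbles is a connected curve which meets $D_i$ without being contained in it. The same is then true of one of its components, which contributes positively. This proves the claim.

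Dividing by $q^{\one_I}$ gives a map $t_I:H^*(D_I)\to F^{-\lambda\cdot\one_I}$ with leading term $q^{-\one_I}\tau_{\one_I}$. Apply Lemma \ref{th:lift}.
\end{proof}

\section{The connection}\label{sec:connection}

If $D$ is not nef, spheres inside $D$ obstruct the preceding argument. Instead we use loop rotation. The equivariant differential commutes with a connection, which has different eigenvalues on different levels of the action filtration.

\subsection{Definition}
Fix $I$, and put $p_0=-\lambda\cdot\one_I$. Let $C$ be the direct summand of the complex defining $F^{p_0}$ where $\lambda\cdot k\in p_0+2\bZ$. Give $q^k\tilde x\in C$ the \emph{level} $j=(\lambda\cdot k-p_0)/2\in\bN$.

We recall the equivariant differential $\partial_\hbar=\sum_l\hbar^l\partial^l$ on $C[\hbar]$, where $\deg(\hbar)=2$; see \cite{Ga} and \cite[Section 7]{PS}. The term $\partial^l$ has degree $1-2l$. It counts solutions on cylinders carrying $l$ circles, at positions $s^1\leq\dots\leq s^l$ and labelled by angles $\vartheta^1,\dots,\vartheta^l\in\bR/\bZ$, up to translation. At the output, the Floer data are rotated by the sum of the angles. When two circles coincide, the equation depends only on the sum of their angles. A circle with angle zero does not affect the equation.

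For fixed slopes, the indices of the $\tilde x$ are bounded, so only finitely many $l$ matter. We can therefore take all data to be small and admissible. By Lemma \ref{th:compact}, whose constant is independent of the number of parameters, $\partial_\hbar$ is defined on $C[\hbar]$. It does not decrease the level.

Choose a closed oriented codimension two submanifold $\Omega\subset M$ dual to $c_1(M)$. We take it disjoint from all orbits of $H$, and of the finitely many $H_w$ relevant to our range of degrees. Define an endomorphism $W$ of $C[\hbar]$ by
\[
W(q^k\tilde x)=(j-y_x\cdot\Omega)\,q^k\tilde x.
\]
A solution $u$ raises the eigenvalue of $W$ by exactly $u\cdot\Omega$.

The following is the construction of \cite[Section 9.1]{PS}, with $\Omega$ in place of the divisor; compare \cite{Se18}. Lift the angles to $[0,1]$. Draw a path on the cylinder from $+\infty$ to $-\infty$, as follows. It starts along $t=0$. On reaching a circle, it travels along it by the lifted angle. Between circles it keeps $t$ constant. Let $\alpha^l$, of degree $2-2l$, count solutions together with a point of this path which is mapped to $\Omega$. Put $\alpha=\sum_l\hbar^l\alpha^l$. As before, this acts on $C[\hbar]$ without decreasing the level.

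Consider the boundaries of the one-dimensional spaces. When the cylinder breaks, the path breaks into paths of the same kind, which gives $\partial_\hbar\alpha-\alpha\partial_\hbar$. Faces where two circles coincide contribute nothing, since the equation and path depend only on the sum of the two lifted angles. The faces $\vartheta^m=0$ and $\vartheta^m=1$ carry the same equation, namely that with the $m$-th circle omitted. Their paths differ by that entire circle. As $m$ and $s^m$ vary, these circles sweep out the cylinder once. So these faces give the count defining $\partial^{l-1}$, weighted by $u\cdot\Omega$. With the appropriate overall sign for $\alpha$, the outcome is
\[
\partial_\hbar\alpha-\alpha\partial_\hbar=\hbar\,(W\partial_\hbar-\partial_\hbar W).
\]
Hence $\nabla=\hbar W+\alpha$ is a filtered $\hbar$-linear chain map.

\subsection{Degeneration}
Consider the spectral sequence of the level filtration on $C[\hbar]$.

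\begin{lemma}\label{th:eigenvalue}
The $k$-th summand of its first page is $H^*(D_{I(k^-)})[\hbar]$, and setting $\hbar=0$ recovers the corresponding summand of $E_1$. On level $j$, we have $\nabla=j\hbar+\nu$ with $\nu^{n+1}=0$.
\end{lemma}

\begin{proof}
Put $w=k^-$. By Lemma \ref{th:small}, the summand is the cohomology of $V_w(H)[\hbar]$ with the low energy part of $\partial_\hbar$. Repeat the constructions above for continuation equations, without dividing by translation. The first gives an equivariant continuation map $V(H_w)[\hbar]\to V(H)[\hbar]$. The second shows that it commutes with $\nabla$ up to homotopy. All these maps preserve $V_w$, by the proof of Lemma \ref{th:invariance}. That lemma, and the $\hbar$-filtration, show that the restricted continuation map is a quasi-isomorphism.

So we may compute using $H_w$. Since it is time-independent near $D_I$, we can take all unperturbed data there to be $(H_w,J_0)$. As in the proof of Proposition \ref{th:low}, every broken low energy solution with input in $D_I$ is a broken gradient line of $f$. It cannot lower the Morse index. If it preserves the index, it is constant and misses $\Omega$. Therefore $\partial^l$ and $\alpha^l$ vanish on $V_w(H_w)$ for $l>0$. The small caps are constant, so $W=j$. Thus $\nabla=j\hbar+\alpha^0$, and $\alpha^0$ raises the Morse index by $2$.
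\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i) and (ii)]
In case (ii), first take $\Bbbk=\bZ$. Let $d_r$ be the differential which raises the level by $r$. Suppose that $r\leq n$ and that $d_1,\dots,d_{r-1}$ vanish. Since $d_r$ commutes with $\nabla$, Lemma \ref{th:eigenvalue} gives
\[
r\hbar\,d_r=d_r\nu-\nu d_r,\qquad\text{hence}\qquad(r\hbar)^{2n+1}d_r=0.
\]
Under our assumptions, multiplication by $r\hbar$ is injective on the first page. So $d_r=0$. Each of these $n$ steps shrinks the range of degrees by a bounded amount, which we allow for in advance.

Take a class in the $(-\one_I)$-th summand with no factor of $\hbar$. Its degree is at most $p_0+2n$. Level $r$ is concentrated in degrees at least $p_0+2r$. So the $d_r$ with $r>n$ also vanish on this class, and it lifts to a cocycle in $C[\hbar]$. Setting $\hbar=0$, we find that the image of $F^{p_0}\to E_1^{p_0}$ contains the $(-\one_I)$-th summand. Since $H^*(D_I)$ is free, there is a linear lift $t_I$. In case (ii), these integral lifts induce lifts over any field. Apply Lemma \ref{th:lift}.
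\end{proof}

\section{Smooth divisors}\label{sec:smooth}

Throughout this section $N=1$, and $s,t$ are the maps from Section \ref{subsec:nef}.

\subsection{The module structure}
The relations can be read off after inverting $q$.

\begin{proof}[Proof of Theorem \ref{th:smooth}]
In the localization $H^*(M)[q^{\pm1}]$, we have $s(x)=x$, $t(b)=q^{-1}\iota_*b$ and $a=q^{-1}[D]\ast_q$. By Lemma \ref{th:lift}, $F^0=s(H^*(M)[q])$, so $F^0$ injects into the localization. The class $q\,t(b)$ lies in $F^0$. The class $a\,s(x)-t(\iota^*x)$ lies in $F^{-\lambda_1}$, and its leading term vanishes by \eqref{eq:kappa}. So it too lies in $F^0$. Computing both classes in the localization gives \eqref{eq:relations}.

Let $Q$ be the module defined by these generators and relations. For $j\geq1$, the second relation expresses $q^ma^js(x)$ through terms of lower degree in $a$. For $m\geq1$, the first replaces $q^ma^jt(b)$ by $q^{m-1}a^js(\iota_*b)$. By induction on $j$, the first arrow in
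\[
H^*(M)[q]\oplus H^*(D)[a]\longrightarrow Q\longrightarrow\SH^*_q(M,D)
\]
is onto. The composition is the isomorphism \eqref{eq:main}. So both arrows are isomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:undeformed}]
By Theorem \ref{th:smooth}, $\SH^*_q(M,D)$ is the cokernel of the endomorphism
\[
m_q=\begin{pmatrix}a-g&-\iota_*\\-\iota^*&q\end{pmatrix}
\]
of $(H^*(M)\oplus H^*(D))[q,a]$. If $m_q(x,b)=0$, then $qax=[D]\ast_qx$. Looking at the highest power of $a$ gives $x=0$, and then $b=0$. So $m_q$ is injective. By the snake lemma, the kernel and cokernel of $q$ on $\SH^*_q(M,D)$ are those of $m_0$. Now apply Proposition \ref{th:properties} to $0\to R\xrightarrow{q}R\to\Bbbk\to0$.
\end{proof}

\begin{example}
Let $D$ be the diagonal in $S^2\times S^2$, so that $X$ completes to $T^*S^2$. In the basis $1,h_1,h_2,h_1h_2$ we have $g(1)=0$, $g(h_i)=1$ and $g(h_1h_2)=h_1+h_2$. One finds
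\[
\operatorname{coker}(m_0)\cong\bZ[a]\oplus\bZ[a]/(2a),\qquad\ker(m_0)\cong\bZ[a].
\]
This agrees with the homology of the free loop space of $S^2$, including its $2$-torsion \cite{CJY}.
\end{example}

\subsection{Comparison with the telescope construction}
The complex $C_q$ of \cite[Section 2.2]{PS} is built from Floer complexes $\CF(w)$, spanned by the orbits in $X$ of Hamiltonians $\bar H_w$ with slopes in $(w,w+1)$, and from shifted copies $\eta\CF(w)$. Its differential includes terms $q^md_m$, with $d_m:\CF(w)\to\CF(w+m)$, and similar continuation terms $q^md_m^\dag$. These count solutions with $u^{-1}(D)=\Sigma$, for equations depending on a degree $m$ divisor $\Sigma$ on the cylinder.

\begin{proposition}\label{th:comparison}
If $D$ is smooth and anticanonical, $H^*(C_q)$ is isomorphic to $\SH^*_q(M,D)$, as defined in \eqref{eq:definition}, as a graded $\Bbbk[q]$-module.
\end{proposition}

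\begin{proof}
Multiply the symplectic form and Hamiltonians of \cite{PS} by $2$, to match our normalization. Choose the $\bar H_w$ as in \cite[Lemma 4.1.6]{PS}. Then orbits in $X$ have nonnegative degree, and $C_q$ has an exhaustive action filtration $F^{\geq-K}C_q$. Fix $K\in\bN$ and a degree bound, and take $w\gg0$. Let $H$ be a small Hamiltonian obtained by perturbing $\bar H_w$ near $D$.

Define $\phi_m:\CF(H)\to\CF(w+m)$, on orbits in $X$, in the same way as $d_m^\dag$, using the parameter space $\mathit{Sym}_m(\bR\times S^1)$. The only change is that cylinders splitting off at the input carry Floer's equation for $H$, regardless of their marked points. Choose the data with bounds as in \cite[Lemma 4.1.6]{PS}.

Because degrees are nonnegative, the relevant $m$ are bounded independently of $w$. So the first part of the proof of Lemma \ref{th:compact} excludes breaking along orbits in $D$. (The Morse-Bott degeneracy of the $\bar H_w$ along $D$ only changes the constant.) The remaining degenerations, which are collisions of marked points and bubbling, have codimension two as in \cite[Proposition 2.3.2]{PS}. Rigid Floer cylinders for $H$ are generically transverse to $D$, and each determines its own $\Sigma$. Hence $\phi=\sum q^m\phi_m$ is a chain map from the complex defining $F^{-2K}$ to $F^{\geq-K}C_q$.

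Filter both sides by powers of $q$; this filtration is finite in each degree. On the $q^j$-piece, $\phi$ is a continuation isomorphism followed by the inclusion of $F^{\geq-K-j}\CF(w)$ into the corresponding part of the undeformed telescope. For $w\geq K+j$, all further continuation maps are homotopy equivalences on that part \cite[Lemma 4.1.5]{PS}. So $\phi$ is a quasi-isomorphism in our range.

Different choices of data give homotopic maps. By gluing, our continuation map followed by the map $\phi$ for $w+1$ is therefore homotopic to $(\sum q^md_m^\dag)\phi$. That is homotopic to $\phi$, by the homotopy $\eta\phi$. We can thus pass to the limit as $K$ and the degree bound go to infinity. All the maps are $q$-linear.
\end{proof}

\section{The skeleton}\label{sec:skeleton}

In this section $\Bbbk$ is a field. We identify the action filtration associated with $\bL$ with the filtration by powers of $T$. Theorem \ref{th:skeleton} then follows from finite generation.

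\subsection{Comparing filtrations}
Call a steep, possibly degenerate, Hamiltonian \emph{$L$-regular} if $A(x)+\deg(l)\neq0$ for all its orbits in $X$ and all nonzero homogeneous $l\in L$. For such a Hamiltonian, define $\HF_+$ using a small nondegenerate perturbation. The following standard argument (see e.g.\ \cite{V}) also shows that the perturbation is immaterial.

\begin{lemma}\label{th:stable}
If $(G_\tau)_{0\leq\tau\leq1}$ is a nondecreasing smooth family of $L$-regular Hamiltonians, then $\HF_+(G_0;L)\to\HF_+(G_1;L)$ is an isomorphism.
\end{lemma}

\begin{proof}
The orbits with $\mu$ at most the degree bound form a compact set, which by steepness lies in $X$. So there is an $\epsilon>0$ such that $|A(x)+\deg(l)|>3\epsilon$ for all relevant generators, also after perturbation. Adding a constant of size at most $2\epsilon$ then does not change the complexes. If $G,G'$ are perturbed members of the family with $|G-G'|<\epsilon$, the continuation maps for
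\[
G-\epsilon<G'<G+\epsilon<G'+2\epsilon
\]
are therefore isomorphisms. Now subdivide the interval.
\end{proof}

Write $\Lambda_m=T^m\Bbbk[T]$. Let $\mathcal N(c;L)$ be the direct limit of $\HF_+(H;L)$ over the steep $H$ with $H|\bL<c$.

\begin{proposition}\label{th:filtrations}
For $c=(1/2-m)\gamma$, the natural maps
\[
\mathcal N(c;\Lambda)\longleftarrow\mathcal N(c;\Lambda_m)\longrightarrow\SH^*(M,D;\Lambda_m)
\]
are isomorphisms.
\end{proposition}

\begin{proof}
After a shift, we may take $m=0$. By Lemma \ref{th:cofinal}, we can use the Hamiltonians $h(\rho)$. The action spectrum has measure zero, so by adding small constants we can make it disjoint from $\Gamma$. An orbit in $X$ has action equal to the intercept $h-\rho h'$, which is a nonincreasing function of $\rho$. If $h(0)<c$, all these actions are less than $\gamma$. Generators of positive action then involve only nonnegative powers of $T$. This deals with the left arrow.

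For the right arrow, take profiles $h_0<h$ as above, with $h_0(0)<c<h(0)$. We may assume that the final slope of $h$ exceeds $h(1)$. Choose $c_0$ with $\max(0,h_0(0))<c_0<c$. The intercept of $h$ equals $c_0$ at some $\rho_0\in(0,1)$. Replace $h$ on $[0,\rho_0]$ by its tangent line at $\rho_0$, which lies above $h_0$ there by convexity. After rounding off near $0$ and $\rho_0$, we get a profile $\check h$ with
\[
h_0<\check h\leq h,\qquad\check h(0)<c.
\]
Both $h$ and $\check h$ have positive intercept on the closure of the region where they differ, and that region is disjoint from $D$. So the linear interpolation between them consists of $\Lambda_0$-regular Hamiltonians. By Lemma \ref{th:stable},
\[
\HF_+(\check h(\rho);\Lambda_0)\longrightarrow\HF_+(h(\rho);\Lambda_0)
\]
is an isomorphism. Hence every class for $h$ comes from $\check h$, and a class for $h_0$ which vanishes for $h$ already vanishes for $\check h$. This gives surjectivity and injectivity in the limit.
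\end{proof}

\subsection{Passing to the completion}
Recall the definition of $\SH^*_M(\bL;\Lambda)$ from \cite{BSV}. Take an increasing sequence of Hamiltonians, cofinal among those which are negative on $\bL$. Let $\mathcal C$ be the telescope of their ordinary Floer complexes over $\Lambda$, so that $H^*(\mathcal C)=\QH$. Let $\mathcal C_m$ be the subcomplex of action greater than $(m-1/2)\gamma$. Then $\SH^*_M(\bL;\Lambda)$ is the cohomology of the degreewise completion $\varprojlim_m\mathcal C/\mathcal C_m$.

\begin{proof}[Proof of Theorem \ref{th:skeleton}]
Put $E=\SH^*(M,D;\Lambda_0)$. The $R$-module $\Lambda_0$ is finitely generated, so it has a finite resolution by graded free modules of finite rank. By Theorem \ref{th:finite} and Proposition \ref{th:properties}(i), $E$ is finitely generated over $\Bbbk[T,a_1,\dots,a_N]$. In particular, its $T$-torsion is killed by a fixed power of $T$. Let $\bar E$ be the image of $E$ in $E[T^{-1}]=\QH$, and set
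\[
P=\bigcap_mT^m\bar E.
\]
Since $\QH$ is finite-dimensional in each degree, this intersection stabilizes degreewise.

By Proposition \ref{th:filtrations}, the inverse system $H^*(\mathcal C_m)$ is $\cdots\xrightarrow{T}E\xrightarrow{T}E$, up to shifts. So there are short exact sequences
\[
0\to\QH/T^m\bar E\to H^*(\mathcal C/\mathcal C_m)\to\ker\big(H^{*+1}(\mathcal C_m)\to\QH\big)\to0.
\]
The right hand terms are copies of the $T$-torsion of $E$, so sufficiently long compositions of their transition maps vanish. The middle system therefore satisfies the Mittag-Leffler condition, and the Milnor sequence gives $\SH^*_M(\bL;\Lambda)=\QH/P$.

It remains to find $P$. Consider the commuting degree zero endomorphisms
\[
b_i=T^{-2/\gamma}[D_i]\ast(\cdot)=T^{(\lambda_i-2)/\gamma}a_i
\]
of $\QH$. The Fitting decomposition is $\QH=\QH_\crit\oplus P'$, where $P'=\sum_{\lambda_i>2}\operatorname{im}(b_i^j)$ for $j\gg0$. If $\lambda_i>2$, then $b_i\bar E\subset T\bar E$. Each graded piece of $\QH$ lies in some $T^{-m_0}\bar E$, so its image under $b_i^j$ lies in $T^{j-m_0}\bar E$. Letting $j\to\infty$ shows that $P'\subset P$.

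Conversely, the projection of $\bar E$ to $\QH_\crit$ is finitely generated over $\Bbbk[T,a_1,\dots,a_N]$. The generators of that ring which have negative degree are the $a_i$ with $\lambda_i>2$, and these act nilpotently on $\QH_\crit$. So the projection is bounded below in degree. No nonzero element of it can then be divisible by all powers of $T$. Hence $P\subset P'$, and $\QH/P=\QH_\crit$.

Finally, by Proposition \ref{th:properties}, the sequences $0\to\Lambda_{m+1}\to\Lambda_m\to T^m\Bbbk\to0$ give an exact couple with first page $\SH^*(X)\otimes\Lambda$. Because the $T$-torsion of $E$ is bounded, its spectral sequence degenerates at a finite page, which is $\bigoplus_mT^m\bar E/T^{m+1}\bar E$. That is the associated graded of a degreewise finite filtration of $\QH/P=\QH_\crit$.
\end{proof}

\end{document}
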